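# Zero-cycles and fixed points on rationally connected varieties in characteristic $p$

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Chow group of zero-cycles of a smooth projective separably rationally connected variety is known to be $\mathbb Z$ over a finite field, and over $k((t))$ when $k$ is algebraically closed of characteristic zero.

We prove the same over $k((t))$ for $k$ algebraically closed of any characteristic, with no assumption on the reduction. The proof covers the $p$-torsion and does not require a regular model of the variety.

The method also shows that, in characteristic $p$, the fixed locus of a finite $p$-group acting on such a variety is rationally chain connected. This fails for groups of order prime to $p$.

## Introduction

Let $K$ be a $C_1$ field and $X$ a smooth, projective, separably rationally connected $K$-variety. Write $A_0(X)$ for the kernel of the degree map $CH_0(X)\to\mathbb Z$. One may ask whether $X$ has the following two properties of projective space.

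(i) The set $X(K)$ is not empty.

(ii) The group $A_0(X)$ is zero.

Let $k$ be algebraically closed. Property (i) holds over function fields of curves over $k$, and hence over $k((t))$, by the theorems of Graber, Harris and Starr [GHS] and of de Jong and Starr [dJS].

Whether (ii) holds is a question of Colliot-Thélène ([CT22, §5.2]; see also [CT11]). He proved it for rational surfaces [CT83]. It holds over finite fields by the work of Kato and Saito [KS]. Over $k((t))$, Kollár [Ko04] proved it when $X$ has good reduction with separably rationally connected special fibre.

For bad reduction in characteristic zero, Z. Tian [Ti] reduced the problem to a statement on one-cycles on rationally connected varieties over $k$. That statement has recently been established, which gives (ii) over $k((t))$ in characteristic zero [IHC, Cor. 1.4]. This approach depends on resolution of singularities and on the minimal model program, neither of which is available in characteristic $p$ in higher dimension.

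Our main result, proved in §5, has no restriction on the characteristic.

**Theorem A.** *Let $k$ be an algebraically closed field and $X$ a smooth, projective, separably rationally connected variety over $k((t))$. Then the degree map $CH_0(X)\to\mathbb Z$ is an isomorphism.*

It follows (Corollary 5.3) that *over a local field of positive characteristic, every zero-cycle of degree zero on such a variety becomes rationally trivial over a finite unramified extension.*

Twisting a constant variety by a wildly ramified extension of $k((t))$ produces varieties with bad reduction. Applied to these, the method gives a geometric statement, proved in §6.

**Theorem B.** *Let $k$ be algebraically closed of characteristic $p>0$, and let $G$ be a finite $p$-group acting on a smooth, projective, separably rationally connected $k$-variety $W$. Then $W^G$ is not empty, and any two of its $k$-points are joined by a chain of rational curves contained in $W^G$.*

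For cyclic groups in characteristic zero, Tian and Zong [TZ] join fixed points by equivariant rational curves. Those curves do not in general lie in the fixed locus.

The proofs have two ingredients. The first is a correction theorem (Theorem 3.1): a curve lying close enough to $X$ can be moved onto $X$, and *the required precision does not depend on the curve*. It is a non-archimedean counterpart of the comb smoothing of Kollár, Miyaoka and Mori [KMM], and of the disc replacement of Gournay [Go] used in [Wu].

The second is a two-parameter family of double covers of the line, along whose degenerate members two marked points exchange sheets (§4). Degenerating covers is the method of [GHS]. There it produces one section; here it connects two given ones.

We do not treat mixed characteristic. Nor do we decide whether R-equivalence is trivial over $k((t))$ in characteristic $p$: the curves by which we join points come from curves over $k$, but need not be rational.

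**Notation**

The field $k$ is algebraically closed, and $\Omega$ always denotes an algebraically closed extension of $k$. An *SRC variety* is a smooth, projective, geometrically integral, separably rationally connected variety of positive dimension.

A field $F$ is *large* if every smooth irreducible $F$-variety with an $F$-point has Zariski dense $F$-points. A field which is henselian for a nontrivial valuation is large.

Two morphisms are *congruent modulo* an ideal $I$ if they agree on the closed subscheme $V(I)$.

Let $X$ be proper over $k(t)$ or $k((t))$. A *disc* in $X$ is a point $\xi\in X(\operatorname{Frac}\Omega[[u,t]])$. Its *boundary* is its image $\xi_\eta\in X(\Omega((u))((t)))$. Its *centre* is its specialization $\xi_0\in X(\Omega((t)))$ along $u=0$.

## 1. The varieties

We shall use the following known results.

**Proposition 1.1.** *Let $X$ be an SRC variety over a field $F$.*

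*(i) If $F$ is algebraically closed and $x,y\in X(F)$, there is a morphism $f:\mathbf P^1\to X$ with $f(0)=x$ and $f(\infty)=y$.*

*(ii) If $F$ is large and $x\in X(F)$, there is an $F$-morphism $f:\mathbf P^1\to X$ with $f(0)=x$ and $f^*T_X$ ample.*

*(iii) If $F$ is the function field of a curve over $k$, then $X(F)\ne\emptyset$.*

*(iv) The group $A_0(X)$ is killed by a positive integer.*

Statement (i) is [Ko96, IV.3.9]. Statement (ii) is Kollár's theorem [Ko99, Thm. 1.4], whose proof uses only that the field is large; see also [Ko04]. Statement (iii) is [dJS]. Statement (iv) follows from the decomposition of the diagonal [CT05, Prop. 11].

Being SRC is an open condition in smooth projective families [Ko96, IV.3.11]. It is stable under products, hence under Weil restriction along finite separable extensions.

## 2. Two uniformity lemmas

In this section and the next, $S$ is a projective scheme over a noetherian ring, $\Delta\subset S$ is an effective Cartier divisor, and $S^\circ=S\setminus\Delta$. We fix a closed subscheme $\mathcal X\subset\mathbf P^r_S$ whose restriction $\mathcal X^\circ$ to $S^\circ$ is smooth with SRC fibres of dimension $d$. On any $S$-scheme, $J$ denotes the ideal generated by that of $\Delta$.

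The first lemma is a form of the Newton lemma of Tougeron and Elkik [El].

**Lemma 2.1.** *Let $Z'\to Z$ be a morphism of quasi-projective $S$-schemes which is smooth above $S^\circ$. For every large enough integer $c$, the following holds.*

*Let $A$ be a noetherian ring, complete with respect to an element $\pi$. Let $\operatorname{Spec}A\to Z$ be a morphism such that $J\subset \pi A$ is invertible, and let $I\subset J^{2c+1}$ be an invertible ideal. Then every $Z$-morphism $\alpha:\operatorname{Spec}A/I\to Z'$ is congruent modulo $J^{-c}I$ to a $Z$-morphism $\operatorname{Spec}A\to Z'$.*

*Proof.* Locally, $Z'$ is defined by an ideal $\mathfrak f$ in an affine space over $Z$. The conormal map on $\mathfrak f/\mathfrak f^2$ is split injective above $S^\circ$, so it has a retraction up to a power of the equation of $\Delta$. By quasi-compactness, for $c$ large, $J^c$ kills $\operatorname{Ext}^1(\beta^*L_{Z'/Z},N)$ for every morphism $\beta$ from an affine scheme to $Z'$ and every module $N$.

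Put $\mathfrak b=J^{-c}I$. The obstruction to extending $\alpha$ to $A/J^c\mathfrak b^2$ lies in
$$\operatorname{Ext}^1(\alpha^*L_{Z'/Z},\,J^c\otimes\mathfrak b/\mathfrak b^2).$$
Its image in $\operatorname{Ext}^1(\alpha^*L_{Z'/Z},\mathfrak b/\mathfrak b^2)$ is the obstruction to extending $\alpha \bmod\mathfrak b$ to $A/\mathfrak b^2$. This image is zero by the choice of $c$.

We thus get a morphism modulo $\mathfrak b^2\subset JI\subset\pi I$, congruent to $\alpha$ modulo $\mathfrak b$. We iterate and pass to the limit, using $Z'(A)=\varprojlim Z'(A/\pi^j)$. ∎

**Definition 2.2.** A *family of frames* consists of:

a) an affine open $S'\subset S$ on which $\Delta$ has an equation $h$, and a standard affine chart $\mathcal X'\subset\mathbf A^r_{S'}$ of $\mathcal X_{S'}$;

b) an affine scheme $e:M\to\mathcal X'$ of finite type, smooth where $h\neq0$;

c) vectors $\varphi_1,\dots,\varphi_d\in\mathcal O(M)[s][1/q]^r$, with $q\in 1+s\,\mathcal O(M)[s]$, which satisfy the equations of $\mathcal X'$ and $\varphi_i(0)=e$.

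We require that the derivatives $v_i=\varphi_i'(0)$ define a map $v:e^*\Omega^1_{\mathcal X/S}\to\mathcal O_M^d$ which is an isomorphism where $h\ne0$.

**Lemma 2.3.** *There are finitely many families of frames with the following property. Let $R$ be a complete discrete valuation ring and $\operatorname{Spec}R\to\mathcal X$ a morphism such that $J$ is neither $0$ nor $R$. Then this morphism lifts to one of the schemes $M$.*

*Proof.* Let $H$ be the $S^\circ$-scheme of $d$-tuples of free morphisms from $\mathbf P^1$ to a fibre of $\mathcal X^\circ$, with the same value at $0$ and linearly independent derivatives there. Evaluation at $0$ is a smooth morphism $H\to\mathcal X^\circ$.

For every large field $F$, the map $H(F)\to\mathcal X^\circ(F)$ is onto. Indeed, take $x\in \mathcal X^\circ(F)$ and $f$ as in Proposition 1.1 (ii). Since $H^1(\mathbf P^1,f^*T(-2))=0$, the derivative at $0$, as a map from the scheme of morphisms sending $0$ to $x$ to the tangent space at $x$, is smooth at $f$. As $F$ is large, the derivatives of free curves defined over $F$ are Zariski dense in this tangent space.

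Cover $\mathcal X$ by finitely many charts $\mathcal X'$. Cover the inverse image of each in $H$ by countably many affine opens $H'$ on which the $d$ universal curves are given by vectors of polynomials in $s$, with a common denominator $q$ satisfying $q(0)=1$. Choose generators $g_1,\dots,g_m$ of $\mathcal O(H')$ over $\mathcal O(\mathcal X')[1/h]$ which include all the coefficients of these polynomials.

For $a\ge0$, the subalgebra $\mathcal O(\mathcal X')[h^ag_1,\dots,h^ag_m]$ of $\mathcal O(H')$ defines a family of frames, once $s$ is replaced by $h^as$. Enumerate all these families as $M_1,M_2,\dots$

If the lemma were false, there would be points $x_i\in\mathcal X(R_i)$ as in the statement, with $x_i$ lifting to none of $M_1,\dots,M_i$. We may assume that they lie in one chart $\mathcal X'$. Let $R$ be a nonprincipal ultraproduct of the $R_i$ and $x\in\mathcal X'(R)$ the resulting point.

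The ring $R$ is a henselian valuation ring in which $h$ is neither zero nor a unit. Let $\mathfrak p=\bigcap_j h^jR$. Both $R_{\mathfrak p}=R[1/h]$ and $R/\mathfrak p$ are henselian valuation rings, and the second is not a field. So the residue field of $R[1/h]$ is large.

By the surjectivity proved above and Hensel's lemma, $x$ lifts to $H(R[1/h])$, hence to $H'(R[1/h])$ for some $H'$. For $a$ large, the $h^ag_j$ take their values in $R$. So $x$ lifts to some $M_j(R)$. Then $x_i$ lifts to $M_j(R_i)$ for infinitely many $i$, a contradiction. ∎

## 3. Correcting approximate sections

**Theorem 3.1.** *There is an integer $n$, depending only on $(S,\Delta,\mathcal X)$, with the following property.*

*Let $O$ be a complete discrete valuation ring with uniformizer $\pi$ and algebraically closed residue field. Let $Y$ be a regular integral scheme, projective and flat of relative dimension $1$ over $O$. Let $Y\to S$ be a morphism such that $0\ne J\subset\pi\mathcal O_Y$. Let $I\subset J^n$ be an invertible ideal, $\sigma:V(I)\to\mathcal X$ an $S$-morphism, and $Q$ a finite set of closed points of $Y$.*

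*Then there is a rational $S$-map $\xi:Y\dashrightarrow\mathcal X$ which, near $Q$, is defined and congruent to $\sigma$ modulo $J^{-n}I$.*

*Proof.* Fix the families of frames of Lemma 2.3. Choose $c$ so large that Lemma 2.1 holds for $\mathcal X\to S$ and for each $M\to\mathcal X'$, and that for each family there is a map $w$ with $w\circ v=h^c$. Put
$$n=5c+1,\qquad \mathfrak a=J^{2c+1},\qquad I_j=\pi^jJ^{-c}I,\qquad \mathfrak b_j=J^{-c}I_j .$$
Thus $\mathfrak b_j\subset J^c\mathfrak a$.

Let $Y_0$ be the special fibre. For an affine open $V\subset Y_0$, let $A_V$ be the ring of functions on $V$ of the $\pi$-adic completion of $Y$. Sections of a coherent sheaf over $V$ will mean sections of its completion.

*Step 1: frames along the components.* For each component $E$ of $Y_0$, choose a nonempty affine open $V_E\subset E$ which meets neither $Q$, nor the other components, nor the horizontal part of $V(I)$. By Lemma 2.1 there is a point of $\mathcal X(A_{V_E})$ congruent to $\sigma$ modulo $I_0$.

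Over the completed local ring at the generic point of $E$, this point lifts to one of our families $M_E$. After shrinking $V_E$, the reduction of this lift modulo $J^{2c+1}$ is defined over $V_E$. Lemma 2.1 then gives
$$m_E\in M_E(A_{V_E}),\qquad e(m_E)\equiv\sigma \bmod I_0 .$$

Consider the coherent sheaf $\mathcal T=\mathcal Hom(\sigma^*\Om^1_{\mathcal X/S},\mathcal O_Y/\mathfrak a)$, where $\Om^1=\Omega^1$ denotes differentials. The $v_i(m_E)$ define sections $v_{E,i}$ of $\mathcal T$ over $V_E$. Since $w\circ v=h^c$, they generate a subsheaf containing $J^c\mathcal T$.

*Step 2: the linear equation.* Put $\mathcal F=\mathcal T\otimes\mathfrak b_0$. Let $\mathcal L_i\subset\mathcal F$ be the coherent subsheaf of sections whose germ at the generic point of each $E$ lies in $\mathfrak b_0v_{E,i}$. Shrinking $V_E$, we may assume that over $V_E$ the sheaf $\mathcal L_i$ equals $\mathfrak b_0v_{E,i}$ and has no embedded point.

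For each $i$ and each $E$, choose a large number of closed points $P\in V_E$, all these points being distinct. Through each $P$ choose a horizontal prime divisor. It meets $Y_0$ only at $P$, since $O$ is henselian. Let $D_i$ be the sum of the divisors chosen for the index $i$. If there are enough points, then
$$H^1(Y,\mathcal L_i(D_i))=0 .$$
Indeed, $\mathcal L_i/\pi$ is a quotient of a sum of line bundles on $Y_0$, and a line bundle of large degree on every component of $Y_0$ has no $H^1$. One concludes by the right exactness of $H^1$ and Nakayama's lemma.

Let $U$ be the complement in $Y_0$ of all the points $P$. It is affine and contains $Q$. For each $P$, choose an affine neighbourhood $V_P\subset V_E$ containing no other chosen point, on which the divisor through $P$ has an equation $u_P$. Put $V_P^*=V_P\setminus\{P\}$. Write $\varphi_P$ and $v_P$ for the $\varphi_i$ and $v_{E,i}$ attached to $P$.

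For every coherent sheaf $\mathcal G$ on $Y$, the theorem on formal functions gives
$$H^1(Y,\mathcal G)=\operatorname{Coker}\Big[\mathcal G(U)\oplus\bigoplus_P\mathcal G(V_P)\to\bigoplus_P\mathcal G(V_P^*)\Big].$$
By Step 1, the sheaf $(J^c\mathcal F+\sum\mathcal L_i)/\sum\mathcal L_i$ has support finite over $O$, hence no $H^1$. So the image of $H^1(Y,J^c\mathcal F)$ in $H^1(Y,\mathcal F)$ lies in the image of $\bigoplus_i H^1(Y,\mathcal L_i)$. Every class in $H^1(Y,\mathcal L_i)$ is represented by polar parts with simple poles along $D_i$.

Multiplication by $\pi^j$ identifies $\mathcal F$ with $\mathcal T\otimes\mathfrak b_j$. We have therefore proved the following, for every $j$.

$(*)$ *Every family of sections $\delta_P\in J^c(\mathcal T\otimes\mathfrak b_j)(V_P^*)$ can be written*
$$\delta_P=\alpha-\beta_P-\gamma_Pv_P/u_P,$$
*with $\alpha\in(\mathcal T\otimes\mathfrak b_j)(U)$, $\beta_P\in(\mathcal T\otimes\mathfrak b_j)(V_P)$ and $\gamma_P\in\mathfrak b_j(V_P)$.*

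*Step 3: iteration.* We construct by induction on $j$ elements
$$\xi\in\mathcal X(A_U),\qquad m_P\in M_E(A_{V_P}),\qquad\varepsilon_P\in\mathfrak a(V_P)$$
such that $\xi\equiv\sigma\bmod\mathfrak b_0$, $m_P\equiv m_E\bmod\mathfrak a$, and, over $V_P^*$,
$$\eta_P:=\varphi_P(m_P,\varepsilon_P/u_P)\equiv\xi\bmod I_j .$$
For $j=0$, take $m_P=m_E$, $\varepsilon_P=0$, and $\xi\equiv\sigma\bmod I_0$ given by Lemma 2.1.

Suppose the data are given for $j$, and write $\mathfrak b=\mathfrak b_j$. Both $\eta_P$ and $\xi$ are congruent to $\sigma$ modulo $\mathfrak a$. Their difference modulo $\mathfrak{ab}$ is therefore a section $\delta_P$ of $\mathcal T\otimes\mathfrak b$. It is the image of their difference modulo $\mathfrak aI_j$, which is a section of $\mathcal T\otimes I_j$. So $(*)$ applies.

By Lemma 2.1, there are $\xi'\in\mathcal X(A_U)$ and $e'_P\in\mathcal X(A_{V_P})$ with
$$\xi'\equiv\xi+\alpha,\qquad e'_P\equiv e(m_P)+\beta_P \pmod{J^{-c}\mathfrak{ab}} .$$
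In particular $e'_P\equiv e(m_P)\bmod\mathfrak b$. Lemma 2.1, applied to $M_E\to\mathcal X'$, gives $m'_P$ with $e(m'_P)=e'_P$ and $m'_P\equiv m_P\bmod J^{-c}\mathfrak b$. Put $\varepsilon'_P=\varepsilon_P+\gamma_P$.

Drop the index $P$. In the coordinates of $\mathcal X'$, write $\varphi(m,s)=e(m)+s\psi(m,s)$, where $\psi\in\mathcal O(M_E)[[s]]^r$ and $\psi(m,0)=v(m)$. Then
$$\eta'-\eta=(e'-e(m))+\frac\gamma u\,\psi\Big(m',\frac{\varepsilon'}u\Big)+\frac\varepsilon u\Big(\psi\Big(m',\frac{\varepsilon'}u\Big)-\psi\Big(m,\frac\varepsilon u\Big)\Big).$$
Modulo $J^{-c}\mathfrak{ab}$, the three terms are $\beta$, $\gamma v/u$ and $0$. Hence
$$\eta'-\xi'\equiv\delta+\beta+\gamma v/u-\alpha=0$$
modulo $J^{-c}\mathfrak{ab}=JI_j\subset I_{j+1}$. The other conditions are preserved because $J^{-c}\mathfrak b\subset\mathfrak a$.

The corrections tend to zero $\pi$-adically. In the limit, $\xi=\varphi_P(m_P,\varepsilon_P/u_P)$ over each $V_P^*$.

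*Step 4: algebraization.* The vector $\varphi_P$ is rational in $s$. Clearing denominators, we see that over $V_P^*$ the point $\xi$ has homogeneous coordinates $g_P\in A_{V_P}^{r+1}$, one of which is invertible on $V_P^*$.

Consider the line subbundle of $\mathcal O^{r+1}$ defined by $\xi$ over $U$, and the kernels of $y\mapsto y\wedge g_P$ over the $V_P$. They glue to a coherent subsheaf of $\mathcal O^{r+1}$ on the completion of $Y$. By Grothendieck's existence theorem, it comes from a subsheaf of $\mathcal O_Y^{r+1}$.

Near $U$, this subsheaf is a line subbundle, so it defines a morphism to $\mathbf P^r_S$ whose completion is $\xi$. By faithful flatness of completed local rings, near $U$ this morphism factors through $\mathcal X$ and is congruent to $\sigma$ modulo $\mathfrak b_0\subset J^{-n}I$. ∎

**Corollary 3.2.** *Let $S=\operatorname{Spec}k[[t]]$ and $\Delta=V(t)$. If $x,y\in\mathcal X(k[[t]])$ are congruent modulo $t^n$, there is a $k((t))$-morphism $f:\mathbf P^1\to\mathcal X^\circ$ with $f(0)=x$ and $f(\infty)=y$.*

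*Proof.* Take $Y=\mathbf P^1_S$, and let $I$ be the product of $t^n$ and the ideals of the sections $0$ and $\infty$. The constant maps $x$, away from $\infty$, and $y$, away from $0$, glue on $V(I)$. Apply the theorem, with $Q$ consisting of the closed points of the two sections. ∎

## 4. A family of double covers

In this section $\mathcal X\subset\mathbf P^r\times\mathbf P^1_k$ is a closed subscheme whose generic fibre $X$ is an SRC variety over $k(t)$. We identify points of $X(\Omega(t))$ with sections of $\mathcal X_\Omega\to\mathbf P^1_\Omega$.

Let $\Gamma$ be the family of projective conics, over the plane $\mathbf A^2$ with coordinates $(a,b)$, given by the affine equation
$$(z-a)(z-b)=tz .$$
The function $t$ makes each conic a double cover of $\mathbf P^1$. Above $t=0$ lie the two points $P_a$, where $z=a$, and $P_b$, where $z=b$. If $a\neq b$, then $t$ is a local parameter at both.

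Over $D=\{ab=0\}$, the conic is a union of two distinct lines. One of them is $\Lambda=\{z=0\}$, which maps isomorphically onto $\mathbf P^1$. *Over the axis $a=0$ the line $\Lambda$ contains $P_a$, and over the axis $b=0$ it contains $P_b$.*

**Proposition 4.1.** *Let $x,y\in X(\Omega(t))$ and $L\ge1$. There are a field $F\supset\Omega(a,b)$ and a $\mathbf P^1$-morphism $\xi:\Gamma_F\to\mathcal X$ whose germs at $P_a$ and $P_b$ are congruent modulo $t^L$ to $x$ and $y$ respectively.*

*Proof.* Let $\Omega'$ be an algebraic closure of $\Omega(b)$, and put $O=\Omega'[[\pi]]$ and $S=\mathbf P^1_O$. Let $\Delta$ be the sum of the special fibre and of a divisor coming from $\mathbf P^1_k$, outside which $\mathcal X$ is smooth with SRC fibres. Let $n$ be the integer of Theorem 3.1 for the pullback of $\mathcal X$ to $S$, and put $a=\pi^{4n}$.

With $z'=t+a+b-z$, the equation of $\Gamma_O$ is $zz'=ab$. Its only singular point is the node of the special fibre, which lies over $t=-b$. Let $Y$ be the minimal resolution.

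The special fibre of $Y$ is a chain $E_0,\dots,E_{4n}$. Along $E_i$, the function $z$ has order $i$ and $z'$ has order $4n-i$. The point $P_b$ specializes to $E_0$, and $P_a$ to $E_{4n}$. Near $E_1\cup\dots\cup E_{4n-1}$, the function $s=z/\pi^{2n}$ defines a morphism to $\mathbf P^1$.

Let $I$ be the product of $J^n$ and the $L$-th power of the ideal of $t=0$. As $b$ is transcendental over $k$, each horizontal component of $V(I)$ meets $E_0$ or $E_{4n}$, and no other $E_i$. Cover $V(I)$ by the three open sets supported on the subchains
$$E_0,\dots,E_n;\qquad E_n,\dots,E_{3n};\qquad E_{3n},\dots,E_{4n},$$
together with the horizontal components that meet them. Here the points lying on the remaining $E_i$ are removed.

On the middle open set we have $I=(\pi^n)$ and $t\equiv-b\bmod\pi^n$. By Proposition 1.1 (i), there is a morphism $f$ from $\mathbf P^1_{\Omega'}$ to the fibre of $\mathcal X$ over $-b$, with $f(0)=x(-b)$ and $f(\infty)=y(-b)$.

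On the three open sets, take the maps $y\circ t$, $f\circ s$ and $x\circ t$. On the first overlap $1/s\equiv0\bmod\pi^n$, and on the second $s\equiv0\bmod\pi^n$. So these maps glue to an $S$-morphism on $V(I)$. Apply Theorem 3.1, with $Q$ consisting of the specializations of $P_a$ and $P_b$, and take $F=\Omega'((\pi))$. ∎

We now spread $\xi$ out. Let $M$ be an integral scheme with a projective dominant morphism $M\to\mathbf A^2_k$. Let $\mathcal C$ be a closed subscheme of $(\mathcal X\times_{\mathbf P^1}\Gamma)\times_{\mathbf A^2}M$ which is flat over $M$. Assume that over a dense open $M^\circ$, on which $ab(a-b)\neq0$, it is the graph of a morphism $\xi$ from $\Gamma$ to $\mathcal X$. For instance, $M$ may be the closure, in the relative Hilbert scheme, of the graph given by Proposition 4.1.

For every geometric point $m$ of $M$, the cycle of $\mathcal C_m$ pushes forward to that of $\Gamma_m$. If $m$ lies over $D$, exactly one component of $\mathcal C_m$ dominates $\Lambda$, and it does so birationally. It defines a section of $\mathcal X$ over the field of $m$, which we denote by $\sigma_m$.

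**Lemma 4.2.** *Let $\operatorname{Spec}\Omega[[u]]\to M$ be a $k$-morphism, with closed point $m$ and geometric generic point $m_1$.*

*(i) Suppose that $m_1$ lies over $D$ and that $\sigma_{m_1}$ is defined over $\Omega((u))$. Then $\sigma_m$ is the specialization of $\sigma_{m_1}$ along $u=0$.*

*(ii) Suppose that $m_1\in M^\circ$ and $a(m)=0\ne b(m)$. Then $\sigma_m$ is the centre of a disc whose boundary is the germ of $\xi$ at $P_a$. The same holds with $a$ and $b$ exchanged.*

*Proof.* In (i), the closure of $\sigma_{m_1}$ lies in $\mathcal C$. Its special fibre contains the specialization of $\sigma_{m_1}$, which dominates $\Lambda$ and is therefore $\sigma_m$.

In (ii), Hensel's lemma gives a root $z\in\Omega[[u,t]]$ of the equation of $\Gamma$, with $z\equiv a\bmod t$ and $z\equiv0\bmod u$. Composing with $\xi$ gives a disc with the stated boundary. Its centre is a point of $\mathcal C_m$ above the generic point of $\Lambda$, hence is $\sigma_m$. ∎

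## 5. Zero-cycles

**Proposition 5.1.** *Let $\mathcal X$ and $X$ be as in §4, let $x,y\in X(k(t))$, and let $L\ge1$. There are points $x_1,\dots,x_s\in X(k(t))$ with the following properties.*

*(i) The points $x_1$ and $x_s$ are the centres of discs, with $\Omega=k$, whose boundaries are congruent modulo $t^L$ to $x$ and $y$ respectively.*

*(ii) For each $i<s$, there are a smooth projective connected $k$-curve $B_i$ and a $k(t)$-morphism $B_i\times_kk(t)\to X$ sending two points of $B_i(k)$ to $x_i$ and $x_{i+1}$.*

*Proof.* Take $\xi$ as in Proposition 4.1, and let $M$ be the normalization of the closure of its graph in the Hilbert scheme. The congruences at $P_a$ and $P_b$ hold over all of $M^\circ$.

Let $M\to M'\to\mathbf A^2$ be the Stein factorization, and let $m'\in M'$ lie over the origin. The morphism $M'\to\mathbf A^2$ is finite and dominant, and $M'$ is integral. By going-down, for each of the two axes there is an irreducible curve through $m'$ which dominates it.

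Lift these to closed irreducible curves in $M$. Both lifts meet the fibre over $m'$, which is connected and projective. So there is a chain of curves in $M$, lying over $D$, from a closed point with $a=0\ne b$ to a closed point with $b=0\ne a$.

Take for the $x_i$ the sections $\sigma_m$ at the ends and at the successive junctions of this chain. Through each end there is a curve meeting $M^\circ$, so Lemma 4.2 (ii) gives (i).

For each curve of the chain, the section attached to its geometric generic point is defined over a finite extension $k(B_i)$ of its function field. It is thus a morphism $B_i\times_kk(t)\to X$. Lemma 4.2 (i) gives (ii). ∎

From now on $O=k[[t]]$ and $K=k((t))$.

**Lemma 5.2.** *Let $\mathcal X'\subset\mathbf P^r_O$ be closed, let $x\in\mathcal X'(O)$, and let $\xi$ be a disc in $\mathcal X'_K$, with $\Omega=k$, such that $\xi_\eta\equiv x\bmod t^L$. Then there are a regular projective model $Y$ of $\mathbf P^1_K$ and an $O$-morphism $Y\otimes O/t^L\to\mathcal X'$ sending the sections $0$ and $\infty$ to $\xi_0$ and $x$ modulo $t^L$.*

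*Proof.* We may write $x=(1:x_1:\dots:x_r)$ and $\xi=(g_0:\dots:g_r)$, where the $g_i\in k[[u,t]]$ have no common factor. By hypothesis, $t$ does not divide $g_0$, and $g_i=g_0x_i+t^Lh_i$ with $h_i\in k[[u,t]]$. By Weierstrass preparation, we may assume that $g_0\in O[u]$ is congruent to a power of $u$ modulo $t$.

The ideal $\mathfrak g=(g_0,\dots,g_r)$ contains a power $(u,t)^N$. Choose $\tilde h_i\in O[u]$ congruent to $h_i$ modulo $u^{N+1}$. Put $\tilde g_0=g_0$ and $\tilde g_i=g_0x_i+t^L\tilde h_i$. Then $\tilde g_i-g_i\in t^Lu\,\mathfrak g$.

Let $Y\to\mathbf P^1_O$ be a sequence of blow-ups of closed points above $u=t=0$ which makes $\mathfrak g$ invertible. The $\tilde g_i$ define a morphism from $Y\otimes O/t^L$, with the point $\infty$ removed, to $\mathbf P^r$.

In the completed local rings above $u=t=0$, this morphism agrees with $\xi$. Elsewhere it is the constant $x$. So it factors through $\mathcal X'$ and extends across $\infty$. ∎

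*Proof of Theorem A.* We may assume $\dim X>0$. Let $\mathcal X\subset\mathbf P^r_O$ be the closure of $X$. Let $n$ be the integer of Theorem 3.1 for $\mathcal X$, and put $L=2n$. We first show that any two points $x,y\in X(K)$ are rationally equivalent.

Choose a $k[t]$-subalgebra $A\subset O$ of finite type containing the coefficients of equations of $\mathcal X$, and homogeneous coordinates of $x$ and $y$, one of which is $1$ in each case. These equations define a smooth scheme with SRC fibres over $A[1/g]$, for some $g\neq0$. As $g$ is a power of $t$ times a unit of $O$, after enlarging $A$ we may take $g=t$.

By Greenberg's approximation theorem [Gr], there is a $k[t]$-homomorphism from $A$ to the henselization of $k[t]$ at $0$ which is congruent to the inclusion modulo $t^L$. We obtain a scheme $\mathcal X'\subset\mathbf P^r_O$ and points $x',y'\in\mathcal X'(O)$ which agree with $\mathcal X,x,y$ modulo $t^L$. The generic fibre of $\mathcal X'$, with its two points, comes from an SRC variety $X'$ over a finite separable extension $F\subset K$ of $k(t)$.

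Apply Proposition 5.1 to the Weil restriction $R_{F/k(t)}X'$ and the points defined by $x'$ and $y'$, with a large exponent in place of $L$. Then apply the natural $K$-morphism $(R_{F/k(t)}X')_K\to X'_K$. If the exponent is large enough, by continuity the boundaries of the two resulting discs are congruent to $x'$ and $y'$ modulo $t^L$.

Apply Lemma 5.2 to these two discs. Extend each morphism $B_i\times_kK\to X'_K$ to a regular blow-up of $B_i\times_kO$. Recall that $\mathcal X'\otimes O/t^L=\mathcal X\otimes O/t^L$. After renumbering, we have:

- smooth projective connected $k$-curves $B_0,\dots,B_s$, with points $p_i,q_i\in B_i(k)$;
- regular projective models $Y_i$ of the $B_i\times_kK$;
- morphisms $\tau_i:Y_i\otimes O/t^{2n}\to\mathcal X$ such that, modulo $t^{2n}$,
$$\tau_0(p_0)=x,\qquad\tau_i(q_i)=\tau_{i+1}(p_{i+1}),\qquad\tau_s(q_s)=y .$$

These curves depend on $\mathcal X'$, but $n$ does not. So Theorem 3.1 gives $K$-morphisms $f_i:B_i\times_kK\to X$ which satisfy the same relations modulo $t^n$. By Corollary 3.2, these congruences are equalities in $CH_0(X)$. Hence
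$$x-y=\sum_if_{i*}(p_i-q_i)\quad\text{in } A_0(X).$$
Each term lies in the image of a homomorphism $\operatorname{Pic}^0(B_i)\to A_0(X)$. The source is divisible, since $k$ is algebraically closed. The target has finite exponent by Proposition 1.1 (iv). So each term is zero.

The same approximation, without the points $x$ and $y$, shows that $X(K)\neq\emptyset$. Indeed, Proposition 1.1 (iii) gives a point of $\mathcal X(O/t^L)$, and Lemma 2.1 applies to it.

Fix $x\in X(K)$, and let $P$ be a closed point of $X$ with residue field $K'$. The field $K'$ is again of the form $k((t'))$. By what we have shown, the $K'$-point defined by $P$ is rationally equivalent to $x$ on $X_{K'}$. Pushing forward to $X$ gives $P=[K':K]\,x$ in $CH_0(X)$. ∎

**Corollary 5.3.** *(i) Theorem A holds over every algebraic extension of $k((t))$, in particular over its perfect closure.*

*(ii) Let $X$ be an SRC variety over $F=\mathbb F_q((t))$. Then $CH_0(X_{F^{\rm nr}})=\mathbb Z$. Every class in $A_0(X)$ vanishes over a finite unramified extension of $F$.*

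*Proof.* Statement (i) follows by passing to the limit over finite extensions.

For (ii), the field $F^{\rm nr}$ is the fraction field of an excellent henselian discrete valuation ring, with completion $\overline{\mathbb F}_q((t))$. A point, or a rational equivalence, over the completion spreads out over a smooth $F^{\rm nr}$-variety having a point in the completion. By [Gr], this variety has Zariski dense $F^{\rm nr}$-points, and we specialize at one of them. ∎

## 6. Fixed points of $p$-groups

Let $k$, $G$ and $W$ be as in Theorem B, with $\dim W>0$, and put $Z=W^G$. For geometric points $z,z'$ of $Z$ with values in the same field, write $z\sim z'$ if they are equal or joined by a chain of rational curves in $Z$. This relation is unchanged by extension of algebraically closed fields. It is preserved under specialization of the pair $(z,z')$, because $Z$ is projective and a limit of chains of rational curves is again such a chain [Ko96, II.2].

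The maximal pro-$p$ quotient of the Galois group of $k((t))$ is free of infinite rank. So $G$ is the Galois group of an extension $k((\tau))/k((t))$. This extension is the completion of a Galois cover $C\to\mathbf P^1_k$ with group $G$, totally ramified over $0$ [Ka].

Put $\mathcal X=(W\times C)/G$. Its generic fibre $X$ is a twisted form of $W$, hence is SRC.

A point $x\in X(\Omega((t)))$ is an equivariant morphism $\operatorname{Spec}\Omega[[\tau]]\to W$. Its value at the closed point is a point $\operatorname{sp}(x)\in Z(\Omega)$, which depends only on the reduction of $x$ modulo $t$ in $\mathcal X$. In particular $Z\neq\emptyset$, by Proposition 1.1 (iii). Conversely, each $z\in Z(\Omega)$ defines a constant section of $\mathcal X$, whose image under $\operatorname{sp}$ is $z$.

**Lemma 6.1.** *Let $\xi$ be a disc in $X$, and let $z$ be the specialization of $\operatorname{sp}(\xi_\eta)$ at $u=0$. Then $z\sim\operatorname{sp}(\xi_0)$.*

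*Proof.* The disc is an equivariant rational map $\operatorname{Spec}\Omega[[u,\tau]]\dashrightarrow W$. Blowing up points of indeterminacy repeatedly, we make it an equivariant morphism. The exceptional fibre is a point or a tree of projective lines.

The strict transforms of $\tau=0$ and $u=0$ meet this fibre in fixed points, whose images in $W$ are $z$ and $\operatorname{sp}(\xi_0)$. The shortest chain of lines between these fixed points is stable under $G$. So is each line of the chain, and it carries two distinct fixed points.

A $p$-group which fixes two points of $\mathbf P^1_\Omega$ acts through $\Omega^\times$, hence trivially. So the chain maps into $Z$. ∎

For a geometric point $z$ of $Z$ and a subfield $k_1\supset k$ of its field, let $\operatorname{rk}(z/k_1)$ be the least transcendence degree of $k_1(z')$ over $k_1$, for $z'\sim z$. Let $\delta\le\dim Z$ be the maximum of $\operatorname{rk}(z/k)$ over all geometric points $z$.

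*Proof of Theorem B.* Fix $y\in Z(k)$, and suppose that some point of $Z$ is not equivalent to $y$. Then there is $x\in Z(\Omega)$ with
$$\operatorname{rk}(x/k)=\delta,\qquad x\not\sim y .$$
Indeed, if $\delta>0$ the second condition follows from the first, and if $\delta=0$ the first is automatic.

Apply Proposition 4.1, with $L=1$, to the constant sections $x$ and $y$. Let $M$ be the closure over $k$ of the pair formed by the graph of $\xi$ and the point $x$, in the product of the Hilbert scheme with $Z$. Let $V\subset Z$ be the closure of $x$. Since $a,b$ are algebraically independent over $\Omega$, the proper morphism $M\to\mathbf A^2\times V$ is onto.

By Raynaud–Gruson flattening [RG], there is a projective birational morphism $\Sigma\to\mathbf A^2$, with $\Sigma$ smooth, such that the strict transform of $M$ is flat over $\Sigma$. Replace $M$ by this transform. The morphism $M\to\Sigma\times V$ is still onto. The inverse image $T\subset\Sigma$ of $D$ is a connected curve.

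For a geometric point $m$ of $M$ over $T$, put $z_m=\operatorname{sp}(\sigma_m)$. Every specialization on a $k$-variety is realized by a morphism from some $\operatorname{Spec}\Omega[[u]]$. So Lemmas 4.2 and 6.1 give the following.

a) If $(m_1,z_1)$ specializes to $(m_0,z_0)$ in $M\times Z$, with $m_1$ over $T$, and if $z_{m_1}\sim z_1$, then $z_{m_0}\sim z_0$.

b) If $a(m)=0\ne b(m)$, then $z_m$ is equivalent to the image of $m$ in $V$.

c) If $b(m)=0\ne a(m)$, then $z_m\sim y$.

Call a point $\theta\in T$ *good* if there is a geometric point $m$ over it such that
$$\operatorname{rk}(z_m/k(\theta))=\delta,\qquad z_m\not\sim y .$$
By b), applied to a point $m$ above the generic point of $V$, closed points of $T$ with $a=0\neq b$ are good. By c), points with $b=0\ne a$ are not. Since $T$ is connected, the next lemma gives a contradiction.

**Lemma 6.2.** *Let $T'$ be a component of $T$, with generic point $\theta$, and let $P\in T'$ be a closed point. Then $P$ is good if and only if $\theta$ is good.*

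Suppose that $P$ is good, and let $m_0$ be a corresponding point. By flatness, $m_0$ is a specialization of a point $m_1$ over $\theta$. By a), we have $z_{m_1}\not\sim y$.

Let $e=\operatorname{rk}(z_{m_1}/k(\theta))\le\delta$. Choose $z_1\sim z_{m_1}$ of transcendence degree $e$ over $k(\theta)$. Since $Z$ is proper, $(m_1,z_1)$ specializes to some $(m_0,z_0)$, and $z_{m_0}\sim z_0$ by a).

The closure of $(\theta,z_1)$ in $T'\times Z$ is irreducible of dimension $e+1$ and dominates $T'$. Its fibre over $P$ has dimension at most $e$ and contains $z_0$. Hence $\delta\le e$, and $\theta$ is good.

Conversely, suppose that $\theta$ is good, and let $m_1$ be a corresponding point. By the definition of $\delta$, there is $z_1\sim z_{m_1}$ of transcendence degree at most $\delta$ over $k$. Its transcendence degree over $k(\theta)$ is at least $\delta$. So $\operatorname{rk}(z_1/k)=\delta$, and the closure of $(\theta,z_1)$ is the product $T'\times V_1$, where $V_1$ is the closure of $z_1$.

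By properness, the closure of $(m_1,z_1)$ maps onto $T'\times V_1$. It therefore contains a point $(m_0,z_0)$ with $m_0$ over $P$ and $z_0$ generic in $V_1$. By a), $z_{m_0}\sim z_0$. Like $z_1$, the point $z_0$ has rank $\delta$ over $k$ and is not equivalent to $y$. So $P$ is good.

This proves the lemma and the theorem. ∎

**Remark 6.3.** The hypothesis that $G$ is a $p$-group cannot be dropped. If $p\ne3$, the group $\mu_3$ acts on the Fermat cubic surface by scaling one coordinate, and the fixed locus is an elliptic curve. By contrast, in the situation of Theorem B every morphism from $W^G$ to an abelian variety is constant on points.
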